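\documentclass[leqno,11pt]{amsart}
\usepackage{amssymb,esint}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\dist}{\mathrm{dist}}

\begin{document}

\title[Convex integration for Chebyshev nets]
{Convex integration for Chebyshev nets: \\ global existence and the critical H\"older exponent}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Hazzidakis' formula forbids a smooth global Chebyshev net on a surface whose total
curvature exceeds $2\pi$ in absolute value. We determine exactly how much regularity
this obstruction needs. Every smooth Riemannian surface diffeomorphic to the plane has a
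global Chebyshev net of class $\C^{1,\alpha}$ with $\alpha=3-2\sqrt2$, and nets of this
class satisfy an $h$-principle. For every larger exponent, Hazzidakis' formula holds.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction.}

Let $(M,g)$ be a smooth Riemannian surface and let $\Omega\subset\R^2$ be open. A
\emph{Chebyshev net} is a $\C^1$ immersion $u:\Omega\to M$ satisfying:
\begin{equation}\label{net}
|\partial_1u|_g=|\partial_2u|_g=1\qquad\mbox{in }\Omega.
\end{equation}
It describes a woven cloth laid on $M$, whose two families of threads cannot stretch but
may cross at any angle $\omega\in(0,\pi)$. We call the net \emph{global} if it is a
diffeomorphism of $\R^2$ onto $M$. The subject of this paper is the passage from
flexibility to rigidity for the $\C^{1,\alpha}$ solutions of (\ref{net}). We find that it
takes place at the exponent:
$$\alpha_*=3-2\sqrt2=0.1715\ldots$$
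The larger part of the paper constructs nets of class $\C^{1,\alpha_*}$ by the corrugation
method of Nash and Kuiper \cite{Nash,Kui}. The last section shows that above $\alpha_*$
every net obeys the classical second order equations.

\subsection{Global nets and the curvature obstruction.}
The question of which surfaces can be clothed goes back to Chebyshev \cite{Che}; see
\cite{Ghys} for its history. For a rectangle $R=[x_0,x_1]\times[y_0,y_1]$, write:
$$\Box_Rf=f(x_1,y_1)-f(x_1,y_0)-f(x_0,y_1)+f(x_0,y_0).$$
If $K$ is the Gauss curvature of $M$, then smooth nets satisfy the formula of Hazzidakis
\cite{Haz}:
\begin{equation}\label{haz}
\Box_R\,\omega=-\int_R K(u)\sin\omega\qquad\mbox{for all }R\subset\Omega.
\end{equation}
The left hand side lies in $(-2\pi,2\pi)$. Hence neither the hyperbolic plane nor the
sphere with one point removed has a smooth global net. In the hyperbolic case, this is
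the core of Hilbert's non-immersion theorem.

The known existence results respect this bound. Bakelman \cite{Bak} and Samelson and
Dayawansa \cite{SD} constructed nets under restrictions on the curvature of geodesic
sectors. Burago, Ivanov and Malev \cite{BIM} obtained a global, not necessarily smooth,
net on each complete simply connected surface with $\int K^+<2\pi$ and $\int K^-<2\pi$.
Larger amounts of curvature have been handled by allowing singular points in the net
\cite{BIM,SCBV}.

However, the definition (\ref{net}) involves only first derivatives, while the derivation
of (\ref{haz}) needs more. This leaves open whether curvature obstructs nets of class
$\C^1$ at all and, if it does not, at which regularity the obstruction appears. To our
knowledge neither question has been answered. Our first result settles the former.

\begin{theorem}\label{global}
Every smooth Riemannian surface diffeomorphic to $\R^2$ has a global Chebyshev net of
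class $\C^{1,\alpha_*}$.
\end{theorem}

Neither completeness nor any bound on the curvature is assumed.

\subsection{Convex integration for Chebyshev nets.}
Call an immersion $u:\Omega\to M$ \emph{short} if $|\partial_1u|_g<1$ and
$|\partial_2u|_g<1$ in $\Omega$. In section \ref{sec_par} we deduce Theorem \ref{global}
from the following $h$-principle.

\begin{theorem}\label{hprin}
Let $\Omega\subset\R^2$ be open, let $u_0:\Omega\to M$ be a smooth short immersion and
let $\varepsilon:\Omega\to(0,\infty)$ be continuous. Then there is a $\C^{1,\alpha_*}$
diffeomorphism $\Psi$ of $\Omega$ onto itself such that $u_0\circ\Psi$ is a Chebyshev net
and:
$$|\Psi(z)-z|<\varepsilon(z)\qquad\mbox{for all }z\in\Omega.$$
\end{theorem}

The proof corrugates the two families of threads in turn. It uses Kuiper's corrugation
\cite{Kui}, written in the integral form of Gromov \cite{Gro}. The H\"older bounds come
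from interpolation as in \cite{CDS}, along doubly exponential frequencies of the kind
used for the Euler equations \cite{BDIS}. The specific difficulty of (\ref{net}) is that
there is no normal direction, so bending one family of threads changes the length of the
other at first order. We control this effect through the mixed derivative
$\partial_1\partial_2u$, which stays much smaller than the other second derivatives.
Estimating it separately is what allows us to reach the endpoint $\alpha_*$.

\subsection{Rigidity above the critical exponent.}
Our second result shows that $\alpha_*$ cannot be increased in either theorem.

\begin{theorem}\label{rigid}
Let $u:\Omega\to M$ be a Chebyshev net of class $\C^{1,\alpha}$, where:
$$\alpha>3-2\sqrt2.$$
Then $\partial_1\partial_2u$ exists and is continuous. In every chart of $M$, with
Christoffel symbols $\Gamma$, it satisfies Servant's equation \cite{Ser}:
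\begin{equation}\label{servant}
\partial_1\partial_2u+\Gamma(u)(\partial_1u,\partial_2u)=0.
\end{equation}
Moreover, the formula (\ref{haz}) holds.
\end{theorem}

\begin{corollary}\label{sharp}
Let $M$ be diffeomorphic to $\R^2$. Assume that $\int_MK$ exists in $[-\infty,\infty]$ and
that $|\int_MK|>2\pi$. Then $M$ has a global Chebyshev net of class $\C^{1,\alpha}$ if
and only if $\alpha\leq3-2\sqrt2$. This applies to the hyperbolic plane and to the
punctured round sphere.
\end{corollary}

The corresponding problem for isometric immersions of surfaces in $\R^3$ was initiated by
Borisov \cite{Bor}. There, positively curved spheres are rigid for $\alpha>2/3$
\cite{Bor,CDS}, while flexibility is known for $\alpha<1/3$ \cite{CHI}.

The closest earlier work on (\ref{net}) comes from conservation laws and applies to the
Euclidean metric. In that case $U=\frac12(\partial_1u-\partial_2u)$ solves, in the
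variables $t=x_1+x_2$ and $x=x_1-x_2$, the strictly hyperbolic and linearly degenerate
system:
$$\partial_tU=\pm\,\partial_x\Big(\sqrt{1-|U|^2}\;\frac{U^\perp}{|U|}\Big).$$
Chen, Vasseur and Yu \cite{CVY} used convex integration to construct non-unique
continuous solutions, close to a constant state, for a class of systems containing this
one. This gives planar $\C^1$ nets which violate (\ref{servant}). In the other direction,
the commutator argument of \cite{CET}, in the general form of \cite{GMS}, yields the
planar case of Theorem \ref{rigid} for $\alpha>1/3$. Our proof rests on the same
quadratic cancellation as \cite{CET,CDS}. We use it to compare neighboring threads at all
scales at once, which produces an estimate that improves itself precisely when
$\alpha>\alpha_*$.

\subsection{Notation.}
Points of $\R^2$ are written $z=(x_1,x_2)=(x,y)$. All H\"older classes are local. Norms
without a subscript are Euclidean. The \emph{deficits} and the \emph{area density} of a
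map $u$ into a Riemannian surface are:
$$\D_i(u)=1-|\partial_iu|_{g(u)}\quad(i=1,2),\qquad
\A(u)=|\partial_1u\wedge\partial_2u|_{g(u)}.$$
For $z\in\Omega$ we put $\delta(z)=\min\{1,\frac12\dist(z,\partial\Omega)\}$. Except in
section \ref{sec_rig}, the letter $C$ stands for absolute constants.

\section{The smooth approximations - preliminary results.}

The goal of this section is to make the deficits small in comparison with the angle
between the threads. We begin with the corrugation, which is the velocity of a sine curve
traversed at constant speed.

Let $p,p'$ be linearly independent vectors in a plane with an inner product. In the next
lemma, $|\cdot|$ is the norm of that inner product. For $s\in\R$ define:
$$P(\vartheta)=p+s\sin\vartheta\;p',\qquad L(s)=\fint_0^{2\pi}|P|\,d\vartheta,\qquad
t(\vartheta)=\frac1{L(s)}\int_0^\vartheta|P|.$$
The map $\vartheta\mapsto t$ is a diffeomorphism of $\R$ commuting with translation by
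$2\pi$. Therefore:
\begin{equation}\label{loop}
\gamma(s,t(\vartheta))=L(s)\frac{P(\vartheta)}{|P(\vartheta)|}
\end{equation}
defines a loop which is $2\pi$-periodic in $t$. It is smooth in $s,t,p,p'$ and in the
inner product.

\begin{lemma}\label{lem_loop}
\begin{itemize}
\item[(i)] We have $|\gamma|=L(s)$, $\fint\gamma\,dt=p$ and $\gamma(0,\cdot)=p$.
Further, $L(0)=|p|$, $L'>0$ on $(0,\infty)$, and $L(s)\to\infty$ as $s\to\infty$.
\item[(ii)] $|\gamma\wedge p'|>\frac13|p\wedge p'|$.
\item[(iii)] Let $p'=Jp$, where $J$ is the rotation by $\pi/2$. Then:
$$L(s)=E(s)|p|,\qquad\gamma(s,t)=p+A(s,t)p+B(s,t)Jp,$$
where $E,A,B$ are smooth functions independent of $p$ and of the inner product. Both $A$
and $B$ vanish at $s=0$ and have zero mean in $t$. The function $\sigma>0$ defined by
$E(\sigma(\xi))=1+\xi$ satisfies:
\begin{equation}\label{sigma}
|\sigma^{(k)}(\xi)|\leq C_k\,\xi^{1/2-k}\qquad\mbox{for all }0<\xi\leq1,\ k\geq0.
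\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
Since $\gamma\,dt=P\,d\vartheta$, the mean of $\gamma$ is $p$. The function $L$ is even
and:
$$L''(s)=\fint\sin^2\vartheta\,\frac{|p\wedge p'|^2}{|P|^3}\,d\vartheta>0.$$
Pairing $\vartheta$ with $-\vartheta$ and using the triangle inequality, we get
$L\geq|p|$ and $L\geq\frac2\pi|s||p'|$. This proves (i). It also gives
$|P|\leq(1+\frac\pi2)L<3L$, and (ii) follows because $P\wedge p'=p\wedge p'$.

If $p'=Jp$, then $|P|=|p|(1+s^2\sin^2\vartheta)^{1/2}$, so $t(\vartheta)$ depends only on
$s$. The form of $\gamma$ is now read off from (\ref{loop}). We have $E(s)=F(s^2)$, where
$F(r)=\fint(1+r\sin^2\vartheta)^{1/2}d\vartheta$ is smooth on $(-1,\infty)$, with
$F(0)=1$ and $F'>0$. Hence $\sigma(\xi)^2=F^{-1}(1+\xi)$ equals $\xi$ times a smooth
positive function on $[0,1]$, which implies (\ref{sigma}).
\end{proof}

The next observation takes care of injectivity.

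\begin{lemma}\label{lem_diff}
A $\C^1$ immersion $\psi:\Omega\to\R^2$ with $|\psi-\id|\leq\delta$ is a diffeomorphism
of $\Omega$ onto itself.
\end{lemma}

\begin{proof}
For $t\in[0,1]$, the map $\psi_t=(1-t)\id+t\psi$ sends each component of $\Omega$ into
itself. This homotopy is proper, because $|z|\leq|\psi_t(z)|+1$ and
$\dist(z,\partial\Omega)\geq\frac23\dist(\psi_t(z),\partial\Omega)$. Thus $\psi$ has
degree $1$ on each component. Since $\det\nabla\psi$ has constant sign there, every point
has exactly one preimage.
\end{proof}

\begin{proposition}\label{prop_pre}
Let $u_0$ and $\varepsilon$ be as in Theorem \ref{hprin} and let $\kappa>0$. There is a
smooth diffeomorphism $\psi$ of $\Omega$ with $|\psi-\id|<\varepsilon$ and:
$$0<\D_i(u_0\circ\psi)<\kappa\,\A(u_0\circ\psi)^2\qquad\mbox{in }\Omega,\quad i=1,2.$$
\end{proposition}

\begin{proof}
{\bf 1.} Pulling the metric back by $u_0$, we may assume that $M=\Omega$ and $u_0=\id$.
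We may also assume that $\varepsilon\leq\delta$. Put $\rho=3^{-8}\kappa\,\A(\id)^2$.

Take a smooth proper function $f:\Omega\to[0,\infty)$ and a smooth $2$-periodic function
$\zeta:\R\to[0,1]$, equal to $1$ on $[-\frac12,\frac12]$ and to $0$ near $1$. Set
$\zeta_j=\zeta(f+j)$ for $j=1,2$. The closed sets $\{\zeta_1=1\}$ and $\{\zeta_2=1\}$
cover $\Omega$. The support of each $\zeta_j$ is a locally finite union of disjoint
compact pieces.

Starting from $\psi=\id$, we make one modification for each of the four pairs
$(i,j)\in\{1,2\}^2$. It will produce a smooth short immersion with
$|\psi-\id|<\varepsilon$ and:
\begin{equation}\label{goal}
\D_i(\psi)<\rho\qquad\mbox{on }\{\zeta_j=1\}.
\end{equation}
It will also preserve the inequalities (\ref{goal}) obtained earlier, and decrease the
area density by a factor of at most $3$. After the four modifications we then have
$\D_i(\psi)<\rho\leq\kappa\,\A(\psi)^2$ in $\Omega$, and Lemma \ref{lem_diff} concludes
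the proof.

\smallskip

{\bf 2.} To treat the pair $(i,j)$, let $p=\partial_i\psi(z)$ and
$p'=\partial_{3-i}\psi(z)$, and use the inner product $g(\psi(z))$. Choose a smooth
function $r$ with $\max\{|p|_g,1-\rho\}<r<1$. By Lemma \ref{lem_loop} (i), the equation
$L(s_*)=r$ defines a smooth function $s_*>0$ on $\Omega$. Put:
$$\bar\gamma(z,t)=\gamma\big(\zeta_j(z)s_*(z),t\big),\qquad
\tilde\psi(z)=\psi(z)+\frac1\lambda\int_0^{\lambda x_i}\big(\bar\gamma(z,t)-p\big)\,dt.$$
The integrand vanishes where $\zeta_j=0$, so we may choose the constant $\lambda$
separately on each piece of the support of $\zeta_j$.

The integral is periodic in its upper limit. Hence, as $\lambda\to\infty$, the quantities:
$$\tilde\psi-\psi,\qquad\partial_i\tilde\psi-\bar\gamma(z,\lambda x_i),\qquad
\partial_{3-i}\tilde\psi-p'$$
tend to $0$ uniformly on the given piece. By Lemma \ref{lem_loop} we have
$|p|_g\leq|\bar\gamma|_g\leq r$, with $|\bar\gamma|_g=r$ where $\zeta_j=1$, and
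$|\bar\gamma\wedge p'|_g>\frac13\A(\psi)$. All the requirements on $\tilde\psi$ thus follow
from strict inequalities on compact sets, and they hold for large $\lambda$.
\end{proof}

\section{The $\C^{1,\alpha}$ approximations - a proof of Theorem \ref{global}, some
heuristics and the parameters.}\label{sec_par}

We first reduce global existence to the $h$-principle.

\medskip

\noindent{\bf Proof of Theorem \ref{global}.}
Identify $M$ with $\R^2$. Choose a smooth, positive, nondecreasing function $G$ on
$[0,\infty)$, constant near $0$, such that $|p|_{g(z)}<G(|z|)|p|$ for all $z$ and all
$p\neq0$. The map $z\mapsto G(|z|)z$ is a diffeomorphism of $\R^2$, and both singular
values of its gradient at $z$ are at least $G(|z|)$. Its inverse $u_0:\R^2\to M$ is
therefore short. Theorem \ref{hprin} yields the global net $u_0\circ\Psi$. \qed

\medskip

\noindent{\bf Where the exponent comes from.}
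This paragraph is only a guide to the next two sections and is not used in the proofs.
At the $q$-th step we remove most of a deficit of size $a_q^2$ from one family of threads,
using a corrugation of slope $a_q$ and frequency $\lambda_q$. Let $m_q$ be the size of
$\partial_1\partial_2u$ after this step. Across the threads, the deficit being removed has
a derivative of order $m_{q-1}$. The slope is the square root of the deficit, so
$m_q\approx m_{q-1}/a_q$. The speed of the other family changes by $m_q/\lambda_q$, and
this must stay below its own deficit $a_{q+1}^2$. For $a_q=\exp(-b^q)$ we arrive at:
$$\lambda_q\approx a_q^{-\left(\frac b{b-1}+2b\right)}.$$
The smallest value of $\frac b{b-1}+2b$ is $3+2\sqrt2=1/\alpha_*$, attained at
$b=1+1/\sqrt2$. The relation $m_q\approx m_{q-1}/a_q$ is not homogeneous. Enlarging all
$a_q$ slightly therefore lowers the frequencies, and this makes room for the constants at
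the endpoint.

\medskip

\noindent{\bf The parameters.}
From now on $N=16$ and $b=1+1/\sqrt2$, so that $2b=2+\sqrt2$ and $2b^2=3+2\sqrt2$. Define:
\begin{gather*}
a_q=\exp\big(-b^q+q^2\big),\qquad m_q=\exp\big((1+\sqrt2)b^q-7q^2\big),\qquad
\nu_q=\exp\big((3+2\sqrt2)b^q\big),\\
\lambda_q=e^{-7q^2}\nu_q,\qquad\mu_q=\frac{\nu_{q-1}}{a_q^2},\qquad
\theta_q=\frac{4a_{q+2}^2}{a_q^2}.
\end{gather*}
Direct calculation gives:
\begin{equation}\label{par}
\begin{aligned}
\frac{m_{q-1}}{a_qm_q}&=e^{-q^2+14q-7},&
\frac{m_q}{\lambda_qa_{q+1}^2}&=e^{-2(q+1)^2},\\
\frac{a_q}{\lambda_qa_{q+2}^2}&=e^{-b^q+8q^2-2(q+2)^2},\qquad&
\lambda_q\Big(\frac{\mu_q}{\lambda_q}\Big)^{N-1}&=e^{-(13\sqrt2-18)b^q+68q^2},
\end{aligned}
\end{equation}
where $13\sqrt2>18$. We also have:
\begin{equation}\label{par2}
a_q\lambda_q^{\alpha_*}=e^{(1-7\alpha_*)q^2}\leq e^{-q^2/5}.
\end{equation}
We write $X\lesssim Y$ when $X\leq e^{Cq}Y$ with an absolute constant $C$. The quantities
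in (\ref{par}) and (\ref{par2}), as well as $\lambda_q/\nu_q$, $1/\lambda_q$, $a_q$ and
$\theta_q$, decay faster than any $e^{-Cq}$. They therefore absorb all such constants when
$q$ is large. In particular, for large $q$:
$$1\leq\mu_q\leq\lambda_q,\qquad
1\leq m_{q-1}\leq\frac{m_{q-1}}{a_q}\leq m_q\leq a_q\lambda_q.$$

\medskip

\noindent{\bf The localization.}
Let $g$ be a smooth metric on $\Omega$ for which $\id$ is short. Write
$\A=\A(\id)=\sqrt{\det g}$, and let $J(v)$ be the rotation by $\pi/2$ in the metric
$g(v)$. Since all entries of $g$ lie in $[-1,1]$, we have:
\begin{equation}\label{J}
\A\leq1,\qquad
J=\frac1\A\begin{bmatrix}-g_{12}&-g_{22}\\g_{11}&g_{12}\end{bmatrix},\qquad
|J|\leq\frac2\A.
\end{equation}
Let $\eta$ be any continuous function on $\Omega$ such that:
\begin{equation}\label{eta}
0<\eta\leq\delta,\qquad\A(v)\geq\tfrac12\A(z)\quad\mbox{whenever }|v-z|\leq\eta(z).
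\end{equation}
Choose a smooth $\tau:\Omega\to(0,1]$, with all derivatives of order at most $2N$ bounded
by $1$, such that:
\begin{equation}\label{tau}
\begin{gathered}
\tau\leq\min\big\{\eta,\ (1+|z|)^{-1},\ \D_1(\id),\ \D_2(\id)\big\},\\
|\nabla^ng(v)|+|\nabla^nJ(v)|\leq\frac1{\tau(z)}\qquad
\mbox{for }0\leq n\leq2N,\quad|v-z|\leq\eta(z).
\end{gathered}
\end{equation}
One may take $\tau=\sum c_k\varphi_k$, where $\{\varphi_k\}$ is a locally finite partition
of unity with compact supports and the $c_k>0$ are small enough.

The sets $\Omega_q=\{\tau\geq2^{-q}\}$ are compact and they exhaust $\Omega$. Fix a smooth
$\chi:\R\to[0,1]$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$, and put
$\chi_q=\chi(2^q\tau)$. Then $\chi_q$ is supported in $\Omega_q$ and equals $1$ on
$\Omega_{q-1}$. The diameter of $\Omega_q$, the derivatives of $\chi_q$ of order at most
$2N$, and the function $1/\tau$ on $\Omega_q$ are all $\lesssim1$.

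\section{The $\C^{1,\alpha}$ approximations - a `step' in a proof of Theorem \ref{hprin}.}

We keep the setting above. The next result corrugates one family of threads. It bounds
the derivatives of order up to $N$ in each variable separately. In this form the estimates
lose no derivatives, so no mollification is needed.

\begin{proposition}\label{step}
There are absolute constants $q_0$ and $C_0$ with the following property. Let $q\geq q_0$
and $\{i,j\}=\{1,2\}$. Let $u:\Omega\to\Omega$ be smooth and satisfy:
\begin{gather}
|u-\id|\leq\tfrac12\eta,\qquad|\nabla u-\mathrm{Id}_2|\leq\tfrac14,\qquad
0<\D_1(u),\D_2(u)\leq\tfrac12\qquad\mbox{in }\Omega,\label{Ha}\\
\D_i(u)\geq a_q^2,\qquad\D_j(u)\geq2a_{q+1}^2\qquad\mbox{in }\Omega_q.\label{Hb}
\end{gather}
Assume also that in $\Omega$, for all $0\leq k,l\leq N$:
\begin{equation}\label{Hc}
|\partial_1^k\partial_2^lu|\leq\nu_{q-1}^{k+l-1}\quad\mbox{if }k+l\geq2,\qquad
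|\partial_1^k\partial_2^lu|\leq m_{q-1}\nu_{q-1}^{k+l-2}\quad\mbox{if }k,l\geq1.
\end{equation}
Write $D=\D_i(u)$. Then there is a smooth field $w$, supported in $\Omega_q$, such that
$\tilde u=u+w$ satisfies (\ref{Hc}) with $m_q,\nu_q$ in place of $m_{q-1},\nu_{q-1}$, and:
\begin{gather}
|w|\leq2^{-q}\eta,\qquad|\nabla w|\leq C_0\frac{\sqrt D}{\A}+2^{-q},\label{Ca}\\
|\nabla w|\lesssim\sqrt D,\qquad|\nabla^2w|\lesssim\sqrt D\,\lambda_q,\label{Cb}\\
\tfrac12\theta_qD\leq\D_i(\tilde u)\leq2D,\qquad
\tfrac12\D_j(u)\leq\D_j(\tilde u)\leq2\D_j(u),\label{Cc}\\
\D_i(\tilde u)\leq2\theta_qD\qquad\mbox{in }\Omega_{q-2}.\label{Cd}
\end{gather}
\end{proposition}

\begin{proof}
By symmetry, let $i=1$. We drop the index $q$ from $a,\lambda,\mu,\theta$, and we put
$\bar m=m_{q-1}/a$. Throughout, $q$ is taken large; in particular $\theta\leq\frac1{16}$.

\smallskip

{\bf 1. The corrugation.} With $A,B,\sigma$ from Lemma \ref{lem_loop}, define:
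\begin{gather*}
\Phi(z,v,p,t)=A(s,t)p+B(s,t)J(v)p,\\
\mbox{where}\quad s=\chi_{q-1}(z)\,\sigma(\xi),\qquad
\xi=(1-\theta)\frac{1-|p|_{g(v)}}{|p|_{g(v)}}.
\end{gather*}
Set:
$$Z(z)=\big(z,u(z),\partial_1u(z)\big),\qquad W(z,t)=\Phi(Z(z),t).$$
The field $W$ vanishes for $z\notin\Omega_{q-1}$, so it extends by zero to a smooth field
on $\R^2\times\R$. It is periodic in $t$, with zero mean. At the point $Z(z)$ we have
$(1+\xi)(1-D)=1-\theta D$. Lemma \ref{lem_loop} thus gives:
\begin{equation}\label{speed}
\theta D\leq1-|\partial_1u+W|_{g(u)}\leq D,
\end{equation}
with equality on the left when $z\in\Omega_{q-2}$.

\smallskip

{\bf 2. Derivatives of $W$.} Let $z\in\Omega_q$. All bounds in this part hold uniformly in
$t$, and they remain valid after applying $\partial_t^r$ with $r\leq N$.

At $Z(z)$ we have $|p|\leq\frac54$ and $|p|_{g(v)}\geq\frac12$. We also have
$\frac12a^2\leq\xi\leq2D\leq1$. Since $A$ and $B$ vanish at $s=0$, it follows from
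(\ref{sigma}), (\ref{J}), (\ref{eta}) and (\ref{tau}) that:
\begin{equation}\label{W0}
|W|\leq C_0\frac{\sqrt D}\A\qquad\mbox{and}\qquad|W|\lesssim\sqrt D.
\end{equation}
By (\ref{sigma}) and (\ref{tau}), the derivatives of $s$ in $(z,v,p)$ of order
$1\leq n\leq2N$ are $\lesssim a^{1-2n}$ at $Z(z)$. Since $a\leq1$, the chain rule gives
the same bound for $\Phi$:
$$|\nabla^n_{z,v,p}\Phi(Z(z),t)|\lesssim a^{1-2n}\qquad\mbox{for }1\leq n\leq2N.$$

Now let $k\leq N-1$, $l\leq N$ and $k+l\geq1$. By (\ref{Ha}) and (\ref{Hc}):
$$|\partial_1^k\partial_2^lZ|\leq C\nu_{q-1}^{k+l},\qquad\mbox{and}\qquad
|\partial_1^k\partial_2^lZ|\leq Cm_{q-1}\nu_{q-1}^{k+l-1}\quad\mbox{if }l\geq1.$$
The derivative $\partial_1^k\partial_2^lW$ is a sum of terms of the form
$\nabla^n\Phi\,[\partial^{\iota_1}Z,\ldots,\partial^{\iota_n}Z]$. Here $1\leq n\leq k+l$,
and the nonzero multiindices $\iota_1,\ldots,\iota_n$ add up to $(k,l)$. When $l\geq1$,
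at least one factor contains $\partial_2$, and we use the second bound for that factor.
Recalling that $\mu=\nu_{q-1}/a^2$, we obtain:
\begin{equation}\label{W1}
\begin{aligned}
|\partial_1^kW|&\lesssim a\,\mu^k&&\mbox{for }1\leq k\leq N-1,\\
|\partial_1^k\partial_2^lW|&\lesssim\bar m\,\mu^{k+l-1}\qquad&&
\mbox{for }0\leq k\leq N-1,\quad1\leq l\leq N.
\end{aligned}
\end{equation}

\smallskip

{\bf 3. Integration along the threads.} Define:
$$H(x,y)=\int_{-\infty}^xW(x',y,\lambda x')\,dx',\qquad w=\chi_qH.$$
Let $W^{[n]}$ be the $n$-th periodic primitive of $W$ in $t$, taken with zero mean. It
obeys (\ref{W1}) and the second bound in (\ref{W0}). Integrating by parts $N-1$ times, we
get:
\begin{equation*}
\begin{split}
H(x,y)=\;&\sum_{n=0}^{N-2}\frac{(-1)^n}{\lambda^{n+1}}
\big(\partial_1^nW^{[n+1]}\big)(x,y,\lambda x)\\
&+\frac{(-1)^{N-1}}{\lambda^{N-1}}\int_{-\infty}^x
\big(\partial_1^{N-1}W^{[N-1]}\big)(x',y,\lambda x')\,dx'.
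\end{split}
\end{equation*}
The last integrand is supported in an interval of length $\lesssim1$. By (\ref{par}) we
have $\mu\leq\lambda$ and $(\mu/\lambda)^{N-1}\leq1/\lambda$, while $a\leq\sqrt D$ in
$\Omega_q$. The formula above and its derivatives in $y$ therefore yield, in $\Omega_q$:
$$|H|\lesssim\frac{\sqrt D}\lambda,\qquad
|\partial_2^lH|\lesssim\bar m\,\lambda^{l-2}\quad\mbox{for }1\leq l\leq N.$$
The derivatives of $H$ containing $\partial_1$ are estimated directly from the identity
$\partial_1H=W(z,\lambda x)$, by (\ref{W0}) and (\ref{W1}). Applying the Leibniz rule and
using $\sqrt D\leq1\leq\bar m$, we conclude that for $0\leq k\leq N$ and $1\leq l\leq N$:
\begin{equation}\label{w}
|\partial_1^kw|\lesssim\sqrt D\,\lambda^{k-1},\qquad
|\partial_1^k\partial_2^lw|\lesssim\bar m\,\lambda^{k+l-2}.
\end{equation}
Moreover, since $\chi_qW=W$:
\begin{equation}\label{w1}
|\partial_1w-W(z,\lambda x)|=|H\,\partial_1\chi_q|\lesssim\frac{\sqrt D}\lambda.
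\end{equation}

\smallskip

{\bf 4. The bounds on $w$ and $\tilde u$.} We have $\eta\geq2^{-q}$ in $\Omega_q$, and
$1/\lambda\leq\bar m/\lambda\leq a$. Hence (\ref{Ca}) follows from (\ref{W0}), (\ref{w})
and (\ref{w1}). The bounds (\ref{Cb}) follow from (\ref{w}), because
$\bar m\leq a\lambda\leq\sqrt D\lambda$ in $\Omega_q$.

Next, the quotients $\lambda/\nu_q$ and $\bar m/m_q$ absorb the constants in (\ref{w}).
Consequently $|\partial_1^k\partial_2^lw|$ is at most $\frac12\nu_q^{k+l-1}$ when
$k+l\geq2$, and at most $\frac12m_q\nu_q^{k+l-2}$ when $k,l\geq1$. Since
$\nu_{q-1}\leq\frac12\nu_q$ and $m_{q-1}\leq\frac12m_q$, the map $\tilde u$ satisfies the
required version of (\ref{Hc}).

\smallskip

{\bf 5. The deficits.} Outside $\Omega_q$ nothing has changed, so let $z\in\Omega_q$. The
segment from $u(z)$ to $\tilde u(z)$ lies within distance $\eta(z)$ of $z$. By (\ref{tau})
and (\ref{w}), we get $|g(\tilde u)-g(u)|\lesssim\sqrt D/\lambda$. The vectors
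$\partial_1u+W$ and $\partial_2u$ have Euclidean norms $\lesssim1$, and their norms in
$g(u)$ are at least $\frac12$. Using (\ref{w}) and (\ref{w1}), we thus obtain:
\begin{align*}
\Big|\D_1(\tilde u)-\big(1-|\partial_1u+W(z,\lambda x)|_{g(u)}\big)\Big|
&\lesssim\frac{\sqrt D}\lambda\leq\frac D{a\lambda}
=\frac{a}{4\lambda a_{q+2}^2}\,\theta D,\\
\big|\D_2(\tilde u)-\D_2(u)\big|
&\lesssim\frac{\bar m}\lambda\leq\frac{m_q}{2\lambda a_{q+1}^2}\,\D_2(u).
\end{align*}
By (\ref{par}), the two left hand sides are at most $\frac12\theta D$ and
$\frac12\D_2(u)$, respectively. Together with (\ref{speed}), this proves (\ref{Cc}) and
(\ref{Cd}).
\end{proof}

\section{The $\C^{1,\alpha}$ approximations - a proof of Theorem \ref{hprin}.}

We now iterate Proposition \ref{step}, alternating the two directions.

\medskip

\noindent{\bf Proof of Theorem \ref{hprin}.}

{\bf 1. Normalization.} Let $\kappa=\min\{2^{-8},(224\,C_0)^{-2}\}$, and let $\psi$ be
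given by Proposition \ref{prop_pre}. From now on, $g$ denotes the metric induced on
$\Omega$ by $u_0\circ\psi$. Then:
\begin{equation}\label{start}
0<\D_i(\id)<\kappa\A^2\qquad\mbox{for }i=1,2.
\end{equation}
Choose $\eta$ as in (\ref{eta}), and so small that $|\psi(v)-z|<\varepsilon(z)$ whenever
$|v-z|\leq\eta(z)$. It suffices to find a Chebyshev net $u:\Omega\to(\Omega,g)$ of class
$\C^{1,\alpha_*}$ with $|u-\id|\leq\eta$. Indeed, $u$ is then a diffeomorphism by Lemma
\ref{lem_diff}, and $\Psi=\psi\circ u$ has all the claimed properties.

Increase $q_0$ so that $q_0\geq4$, and so that for all $q\geq q_0$:
$$\theta_q\leq\tfrac1{16},\qquad2a_{q+1}^2\leq2a_q^2\leq2^{-q}.$$
By (\ref{tau}), we then have:
\begin{equation}\label{fresh}
\D_1(\id),\ \D_2(\id)\geq2a_q^2\geq2a_{q+1}^2\qquad\mbox{in }\Omega_q.
\end{equation}

\smallskip

{\bf 2. Induction on steps.} Set $u_{q_0-1}=\id$. For $q\geq q_0$, let
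$u_q=u_{q-1}+w_q$ be obtained from $u_{q-1}$ by Proposition \ref{step}, with the direction
$i=i(q)\in\{1,2\}$ of the same parity as $q$. Write $D_q=\D_{i(q)}(u_{q-1})$.

The hypotheses at $q=q_0$ hold by (\ref{start}) and (\ref{fresh}). Assume that the steps
$q_0,\ldots,q$ have been carried out. We verify the hypotheses for the step $q+1$.
Condition (\ref{Hc}) is among the conclusions of the step $q$. In $\Omega_q$, the bounds
(\ref{Hb}) and (\ref{Cc}) give:
$$\D_{i(q+1)}(u_q)\geq a_{q+1}^2,\qquad
\D_{i(q)}(u_q)\geq\tfrac12\theta_qa_q^2=2a_{q+2}^2.$$
In $\Omega_{q+1}\setminus\Omega_q$ the same bounds follow from (\ref{fresh}), since
$u_q=\id$ outside $\Omega_q$. This proves (\ref{Hb}).

To check (\ref{Ha}), fix $z\in\Omega$, and let $n_0$ be the first index $n\geq q_0$ with
$z\in\Omega_n$. The steps preceding $n_0$ change nothing near $z$. By (\ref{Cc}), each step
keeps both deficits positive and at most doubles them. For $n\geq n_0+2$ we have
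$z\in\Omega_{n-2}$, so that (\ref{Cd}) and (\ref{Cc}) give:
\begin{equation}\label{decay}
D_{n+2}(z)\leq4\theta_nD_n(z)\leq\tfrac14D_n(z),
\end{equation}
whenever the left hand side has been defined. Since $D_n(z)\leq8\kappa\A(z)^2$ for
$n\leq n_0+3$, it follows that:
\begin{equation}\label{geom}
D_n(z)\leq64\,\kappa\,\A(z)^2\,2^{-(n-n_0)}\qquad\mbox{for }n_0\leq n\leq q+1.
\end{equation}
The two deficits of $u_q$ are $D_{q+1}$ and $\D_{i(q)}(u_q)\leq2D_q$. Both are thus at
most $128\kappa\leq\frac12$. Summing (\ref{Ca}) and using (\ref{geom}), we also get:
\begin{equation}\label{close}
|u_q-\id|\leq2^{1-q_0}\eta\leq\tfrac12\eta,\qquad
|\nabla u_q-\mathrm{Id}_2|\leq28\,C_0\sqrt\kappa+2^{1-q_0}\leq\tfrac14.
\end{equation}
This proves (\ref{Ha}) and completes the induction.

\smallskip

{\bf 3. Convergence in $\C^{1,\alpha_*}$.} Let $\mathcal B\subset\Omega$ be a closed disc.
For all large $n$, the bound (\ref{decay}) holds throughout $\mathcal B$. By the definition
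of $\theta_n$, it reads:
$$\frac{D_{n+2}}{a_{n+2}^2}\leq16\,\frac{D_n}{a_n^2}.$$
Hence $\sqrt{D_q}\leq C_{\mathcal B}2^qa_q$ in $\mathcal B$, with $C_{\mathcal B}$
independent of $q$. Interpolating between the two bounds in (\ref{Cb}) and using
(\ref{par2}), we obtain:
$$\|\nabla w_q\|_{\C^{0,\alpha_*}(\mathcal B)}
\leq C_{\mathcal B}\,e^{Cq}a_q\lambda_q^{\alpha_*}
\leq C_{\mathcal B}\,e^{Cq-q^2/5}.$$
This bound is summable, and so is the bound on $|w_q|$ in (\ref{Ca}). Therefore $u_q$
converges in $\C^{1,\alpha_*}$, on every such disc, to a map $u$. By (\ref{close}), $u$ is
an immersion and $|u-\id|\leq\eta$. By (\ref{geom}), $\D_1(u)=\D_2(u)=0$. \qed

\section{Rigidity results for $\alpha>3-2\sqrt2$ - a proof of Theorem \ref{rigid}.}
\label{sec_rig}

Let $u$ be a Chebyshev net of class $\C^{1,\alpha}$, with $0<\alpha<1$. Fix a closed
square $Q\subset\Omega$ of side $h_Q\leq1$, whose image lies in one chart of $M$. We regard
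$u$ and $T_i=\partial_iu$ as $\R^2$-valued functions on $Q$. Taking $Q$ small, we may
assume that:
\begin{equation}\label{trans}
|\det(p_1,p_2)|\geq c>0\qquad\mbox{for all }p_1\in\mathrm{conv}\,T_1(Q),\quad
p_2\in\mathrm{conv}\,T_2(Q).
\end{equation}
In this section, constants may depend on $u$, $g$, $Q$ and the exponents. All squares and
rectangles have sides parallel to the axes. For $0<h\leq h_Q$, define:
$$\Lambda(h)=\sup\Big\{\frac{|\Box_Ru|}h;\ R\subset Q\mbox{ is a square of side }h\Big\}.$$
This quantity measures how far the cells of the net are from parallelograms.

The key estimate has a simple geometric meaning. Opposite sides of a cell have the same
length, so their chords differ in length only if one side is more wrinkled than the other.
The wrinkles of the two sides are in turn compared through the smaller cells lying between
them.

\begin{lemma}\label{key}
If $\Lambda(h)\leq Ch^\beta$ for some $\beta>0$ and all $h\leq h_Q$, then:
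\begin{equation}\label{rec}
\Lambda(h)\leq Ch+C\sum_{n=0}^\infty\min\big\{h_n^{2\alpha},\ h\,h_n^{\alpha+\beta-1}\big\},
\qquad\mbox{where }h_n=2^{-n}h.
\end{equation}
\end{lemma}

\begin{proof}
Let $R=I\times[y,y+h]\subset Q$, where $I=[x,x+h]$. Denote by
$\langle\cdot,\cdot\rangle_0$ and $|\cdot|_0$ the constant inner product $g(u(x,y))$ and
its norm. Consider the following two functions on $I$:
$$S^-=T_1(\cdot,y),\qquad S^+=T_1(\cdot,y+h).$$
Since $g\circ u$ is Lipschitz, (\ref{net}) gives $|S^\pm|_0^2=1+O(h)$.

Divide $I$ into $2^n$ intervals of length $h_n$. Let $S_n^\pm$ be the function equal, on
each of them, to the average of $S^\pm$ over that interval. Put
$\Delta_n^\pm=S_{n+1}^\pm-S_n^\pm$. For each choice of sign, the functions
$S_0^\pm,\Delta_0^\pm,\Delta_1^\pm,\ldots$ are mutually orthogonal in $L^2(I)$. Therefore:
\begin{equation}\label{pyth}
|S_0^\pm|_0^2+\sum_{n=0}^\infty\fint_I|\Delta_n^\pm|_0^2=\fint_I|S^\pm|_0^2=1+O(h).
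\end{equation}

The H\"older continuity of $T_1$ yields $|\Delta_n^\pm|\leq Ch_n^\alpha$. On the other
hand, on an interval $I'$ of the $n$-th subdivision we have:
$$S_n^+-S_n^-=\frac1{h_n}\Box_{I'\times[y,y+h]}\,u.$$
This rectangle is a stack of $2^n$ squares of side $h_n$, and $\Box$ is additive. Hence
$|S_n^+-S_n^-|\leq2^n\Lambda(h_n)\leq Ch\,h_n^{\beta-1}$. Combining the two bounds, we get:
$$\Big||\Delta_n^+|_0^2-|\Delta_n^-|_0^2\Big|
\leq|\Delta_n^++\Delta_n^-|_0\,|\Delta_n^+-\Delta_n^-|_0
\leq Ch_n^\alpha\min\big\{h_n^\alpha,\ h\,h_n^{\beta-1}\big\}.$$

Now put $X=h^{-1}\Box_Ru=S_0^+-S_0^-$ and $p_1=\frac12(S_0^++S_0^-)$. Subtracting the two
identities (\ref{pyth}) shows that:
$$2|\langle X,p_1\rangle_0|=\Big||S_0^+|_0^2-|S_0^-|_0^2\Big|$$
is bounded by the right hand side of (\ref{rec}). The same vector $X$ is also the difference
of the averages of $T_2$ over the two vertical sides of $R$. Repeating the argument, we
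obtain the same bound for $|\langle X,p_2\rangle_0|$, with some
$p_2\in\mathrm{conv}\,T_2(Q)$. By (\ref{trans}), these two products control $|X|$.
\end{proof}

\begin{proposition}\label{boot}
If $\alpha>3-2\sqrt2$, then $\Lambda(h)\leq Ch$.
\end{proposition}

\begin{proof}
Call $\beta\in(0,1]$ admissible if $\Lambda(h)\leq Ch^\beta$ for some $C$ and all
$h\leq h_Q$. The admissible exponents form an interval containing $(0,\alpha]$. Let
$\bar\beta$ be its supremum.

Suppose that $\beta<1-\alpha$ is admissible, and put $\ell=h^{1/(1+\alpha-\beta)}$. In
(\ref{rec}), use the first entry of the minimum when $h_n\leq\ell$, and the second when
$h_n>\ell$. Both sums are geometric, and so:
$$\Lambda(h)\leq C\big(h+\ell^{2\alpha}+h\,\ell^{\alpha+\beta-1}\big)
\leq C\big(h+h^{\beta'}\big),\qquad\mbox{where }\beta'=\frac{2\alpha}{1+\alpha-\beta}.$$
Thus $\min\{1,\beta'\}$ is admissible. The assumption $3-2\sqrt2<\alpha<1$ gives
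$8\alpha>(1+\alpha)^2$, whence:
$$\beta'-\beta=\frac{\beta^2-(1+\alpha)\beta+2\alpha}{1+\alpha-\beta}
\geq\frac{8\alpha-(1+\alpha)^2}8>0.$$
This gain is independent of $\beta$. If $\bar\beta\leq1-\alpha$, then taking $\beta$
slightly below $\bar\beta$ produces an admissible exponent larger than $\bar\beta$, which
is impossible.

Hence some $\beta>1-\alpha$ is admissible. For this $\beta$, (\ref{rec}) gives:
$$\Lambda(h)\leq Ch+Ch\sum_{n=0}^\infty h_n^{\alpha+\beta-1}\leq Ch.\qedhere$$
\end{proof}

\medskip

\noindent{\bf Proof of Theorem \ref{rigid}.}

{\bf 1.} We may assume that $\alpha<1$. By Proposition \ref{boot}, we have
$|\Box_Ru|\leq C|R|$ for every square $R\subset Q$. By additivity this extends to
rectangles with commensurable sides, and by continuity to all rectangles in $Q$. Letting
one side shrink to zero, we see that $T_1$ is uniformly Lipschitz in $y$, and that $T_2$
is uniformly Lipschitz in $x$. In particular, the distribution
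$\partial_1\partial_2u=\partial_2T_1=\partial_1T_2$ is a bounded function.

Let $Y$ denote the left hand side of (\ref{servant}). We may now differentiate
$|T_1|_g^2=1$ in $y$ and $|T_2|_g^2=1$ in $x$, which gives:
$$g(Y,T_1)=g(Y,T_2)=0\qquad\mbox{a.e. in }Q.$$
Since $T_1$ and $T_2$ are linearly independent, $Y=0$ almost everywhere. The field
$\Gamma(u)(T_1,T_2)$ is continuous, so $\partial_2T_1$ and $\partial_1T_2$ exist in the
classical sense and (\ref{servant}) holds everywhere.

\smallskip

{\bf 2.} Both sides of (\ref{haz}) are additive under subdivision, so it is enough to
consider $R\subset Q$. Choose a smooth orthonormal frame $(f_1,f_2)$ on the chart, oriented
like $(T_1,T_2)$. Let $\varpi=g(\nabla f_1,f_2)$ be its connection form, so that
$d\varpi=-K\,dA$. Write $T_i=\cos\phi_i\,f_1+\sin\phi_i\,f_2$, with continuous angles
satisfying $\phi_2-\phi_1=\omega$.

Equation (\ref{servant}) says that each $T_i$ is parallel along the threads of the other
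family. In terms of the angles:
$$\partial_2\phi_1=-\varpi(T_2),\qquad\partial_1\phi_2=-\varpi(T_1).$$
Integrate the first identity over the vertical sides of $R$, and the second over the
horizontal sides. Stokes' theorem, which is valid for $\C^1$ maps, then yields:
$$\Box_R\,\omega=\Box_R\phi_2-\Box_R\phi_1=\int_{\partial R}u^*\varpi
=\int_Ru^*d\varpi=-\int_RK(u)\sin\omega.$$
This is (\ref{haz}). \qed

\medskip

\noindent{\bf Proof of Corollary \ref{sharp}.}
For $\alpha\leq\alpha_*$, apply Theorem \ref{global}. Conversely, let $u$ be a global net
of class $\C^{1,\alpha}$ with $\alpha>\alpha_*$. The sets $M_n=u([-n,n]^2)$ increase to
$M$, and (\ref{haz}) gives $|\int_{M_n}K|<2\pi$ for all $n$. Applying the monotone
convergence theorem to $K^+$ and $K^-$, we get $|\int_MK|\leq2\pi$, contrary to the
assumption. \qed

\end{document}
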